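\documentclass{amsart}
\usepackage{amsmath,amssymb}

\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\Hom}{Hom}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\wt}{\widetilde}
\renewcommand{\epsilon}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{claim}{Claim}
\newtheorem{problem}{Problem}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem*{rems}{Remarks}
\numberwithin{equation}{section}

\title{Realizable pseudogroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\tableofcontents

\section*{Introduction}

This paper is about the transverse dynamics of foliations of compact
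spaces. That dynamics is recorded by the holonomy pseudogroup, and
A.~Haefliger asked which pseudogroups arise in this way from closed
manifolds \cite{Ha84,Ha85,Ha02}; they are called realizable. A
necessary and sufficient condition is given here. It is valid in every
codimension and every class of differentiability, and also for compact
foliated spaces with arbitrary transversals. The condition bears on a
finite system of generators of the pseudogroup, and will be called
compressibility.

Haefliger found a necessary condition, compact generation, and asked
whether it is sufficient. G.~Meigniez showed that it is not, by means of
a pseudogroup of the real line \cite{Me10}. He also realized many
compactly generated pseudogroups of dimension one on manifolds of
dimension three or four \cite{Me16}. In higher codimension, the
published results deal mostly with a finitely generated dense subgroup
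of a simply connected Lie group $G$, which is to be made the holonomy
group of a Lie foliation. This can be done if $G$ is compact or
nilpotent \cite{Ha84,Gh}. The solvable case is studied in
\cite{Me95,Me97}, and a dyadic lattice is realized in \cite{HMM}. To my
knowledge, no characterization of realizable pseudogroups has been
available, either for manifolds or for foliated spaces; compare
\cite{Ra} and \cite[Remark~8]{AM}.

A related idea appears in the work of J.~A.~\'Alvarez L\'opez and A.~Candel
on equicontinuous foliated spaces \cite{AC}. They observe that the
generators coming from a finite foliated atlas are \emph{recurrent}: a
word of bounded length moves any point into a fixed relatively compact
part of the transversal. This is what gives the orbits a well defined
coarse geometry. Under equicontinuity, they also obtain domains of
uniform size for the holonomy maps, and use them to push a whole leaf
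onto its neighbors. Here a motion resembling the first of these is performed
continuously, and on all the simplices spanned by the generators instead
of the vertices alone. A pseudogroup is compressible when such a motion
exists.

The main result is that compressible and realizable pseudogroups are the
same (Theorem~\ref{t:main}). The problem is thereby reduced to finding
one continuous map, which need not be injective, smooth, or homotopic to
the identity. Such maps can be produced by obstruction theory, and two
applications are made. First, a compactly generated quasi-analytic
pseudogroup of diffeomorphisms is realizable if its Cayley graphs are
uniformly Gromov hyperbolic, or just have contractible Rips complexes at
one scale (Theorem~\ref{t:rips}). Second, the holonomy groups of minimal
Lie foliations are characterized, for every simply connected $G$, by a
connectivity property of a finite complex (Theorem~\ref{t:lie}). It
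follows that compact generation is sufficient whenever a maximal compact
subgroup of $G$ has codimension at most one. The criterion calls for the
choice of a finite system, so it is not a decision procedure, and it
gives no control on the dimension of the leaves.

The compact foliated space is obtained by turning the given map into an
embedding and passing to the orbit space of the complement of its
attractor. This way of closing up a manifold is that of M.~Hirsch's
foliation \cite{Hi} and of M.~Kato's complex manifolds \cite{Ka}, and the
embedding imitates Smale's solenoid. In homotopy theory it is related to
M.~Mather's finiteness trick \cite{Ma}, and to the fiber smoothing
theorems of A.~Casson and D.~Gottlieb \cite{CG}.

\section{Pseudogroups and cocycles}\label{s:cocycles}

This section fixes the language. For foliated spaces, regular covers,
holonomy pseudogroups and equivalences, see \cite[\S\S1--2]{AC} and
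\cite{CC}.

Throughout, $\HH$ is a pseudogroup of local transformations of a locally
compact Polish space $Z$, and $\GG$ is its groupoid of germs with the
\'etale topology, which need not be Hausdorff. The set of germs at $z$ is
denoted by $\GG_z$, and the target of $\gamma\in\GG_z$ by $\gamma(z)$.
The pseudogroup is \emph{of class $C^k$} ($k=1,2,\dots,\infty,\omega$) if
$Z$ is a $C^k$ manifold and $\HH$ consists of $C^k$ diffeomorphisms. When
such a class is given, ``smooth'' means $C^k$. Otherwise it means
continuous, with continuous derivatives of all orders along the leaves.

The pseudogroup $\HH$ is \emph{realizable} if it is equivalent to the
holonomy pseudogroup of a compact foliated space; no differentiability is
required in this definition. A \emph{system of compact generation} on a
relatively compact open set $U$ meeting every orbit is a finite symmetric
set generating the restriction of $\HH$ to $U$, each of whose elements
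extends, within $\HH$, to a neighborhood of the closure of its domain. If
one exists, $\HH$ is \emph{compactly generated}. Then $U$ may be chosen
at will, and every realizable pseudogroup has this property \cite{Ha85}.

An \emph{$\HH$-space} is a space $B$ with an open cover $\{B_i\}$ and
continuous maps $f_i:B_i\to Z$ and $\gamma_{ij}:B_i\cap B_j\to\GG$, where
$\gamma_{ij}(x)$ is a germ from $f_j(x)$ to $f_i(x)$ and
$\gamma_{ij}\gamma_{jl}=\gamma_{il}$. It has an associated principal
bundle $\wt B\to B$. Over $B_i$, this consists of the pairs $(x,\gamma)$
with $\gamma\in\GG$ of target $f_i(x)$, and the pair $(x,\gamma)$ over
$B_j$ is identified with $(x,\gamma_{ij}(x)\gamma)$ over $B_i$. The
groupoid acts on $\wt B$ on the right. The source of $\gamma$ defines a
map $\wt B\to Z$, whose fiber over $z$ is denoted by $\wt B_z$.

An \emph{$\HH$-map} $r:B\to B'$ is a continuous map together with a
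continuous equivariant lift $\wt B\to\wt B'$ over $Z$. The lift is also
denoted by $r$. Since $\GG$ is \'etale, around each point
\begin{equation}\label{e:local}
f'_j\circ r=h\circ f_i\quad\text{for some $h\in\HH$.}
\end{equation}

A foliated space is \emph{modeled on $\HH$} if it is an $\HH$-space whose
maps $f_i$ are the transverse projections of flow boxes onto open subsets
$Z_i$ of $Z$.

\begin{lemma}\label{l:holonomy}
The holonomy pseudogroup of a foliated space $M$ is equivalent to $\HH$
if and only if $M$ can be modeled on $\HH$ so that every $\wt M_z$ is
nonempty and connected.
\end{lemma}

\begin{proof}
After refining the atlas, an equivalence identifies the local
transversals with open subsets of $Z$, and so models $M$ on $\HH$. For
any such model, the manifold $\wt M_z$ is covered by lifts of plaques,
indexed by the pairs $(i,\gamma)$ with $\gamma\in\GG_z$ and
$\gamma(z)\in Z_i$. Two of them, $(i,\gamma)$ and $(j,\gamma')$, are in
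the same component exactly when $\gamma'\gamma^{-1}$ is the holonomy germ
of a chain of plaques joining the plaques below them. So all $\wt M_z$
are nonempty and connected exactly when the sets $Z_i$ together meet
every orbit and every germ of $\HH$ between them is a holonomy germ. This
says that the inclusions $Z_i\to Z$ generate an equivalence.
\end{proof}

\section{Compressible pseudogroups}

\begin{defn}
A \emph{finite system} $\Delta$ in $\HH$ consists of a finite set $I$,
open sets $Z_i\subset Z$ ($i\in I$), and possibly empty transformations
$h_{ij}\in\HH$ from open subsets of $Z_j$ to open subsets of $Z_i$, such
that $h_{ii}$ is the identity of $Z_i$ and $h_{ji}=h_{ij}^{-1}$.
\end{defn}

For nonempty $\sigma\subset I$, let $Z_\sigma$ be the set of families
$(z_i)_{i\in\sigma}$ such that $z_i=h_{ij}(z_j)$, and
$h_{ij}\circ h_{jl}=h_{il}$ around $z_l$, for all $i,j,l\in\sigma$. Each
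coordinate identifies $Z_\sigma$ with an open subset of $Z$. The
\emph{complex} of $\Delta$ is
$$
|\Delta|=\Big\{(t,z)\ \Big|\ t\in[0,1]^I,\ \sum t_i=1,\
z\in Z_{\supp t}\Big\}\;,
$$
where $\supp t=\{i\mid t_i>0\}$. It is topologized so that each set
$\{t_i>0\}$ is open and is embedded in $\R^I\times Z_i$ by $(t,z_i)$. The
maps $z_i$ and the germs of the $h_{ij}$ make it an $\HH$-space.

The fiber of $\wt{|\Delta|}$ over $z$ is the flag complex of a graph. The
vertices are the pairs $(i,\gamma)$ with $\gamma\in\GG_z$ and
$\gamma(z)\in Z_i$, and $(j,\gamma)$ is joined to $(i,h_{ij}\gamma)$ for
$i\ne j$ whenever the latter is defined. The system is \emph{generating}
if all these graphs are nonempty and connected. This means that
$\bigcup Z_i$ meets every orbit and the $h_{ij}$ generate the pseudogroup
induced by $\HH$ on $\bigsqcup Z_i$.

\begin{defn}\label{d:compressible}
A \emph{compression} of an $\HH$-space is an $\HH$-map of it to itself
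whose image is contained in a compact set. The pseudogroup $\HH$ is
\emph{compressible} if the complex of some generating finite system has a
compression.
\end{defn}

\begin{rems}
(i) Recurrence, in the sense of \cite[\S4]{AC}, moves each vertex of the
above graphs into a relatively compact part of the transversal. A
compression makes such a choice for all points of the flag complexes,
continuously and equivariantly.
\newline
(ii) The condition is topological, and no manifold appears in it.
\end{rems}

\begin{theorem}\label{t:main}
For a pseudogroup $\HH$ of local transformations of a locally compact
Polish space, the following are equivalent:
\begin{itemize}
\item[(a)] $\HH$ is realizable;
\item[(b)] $\HH$ is compressible;
\item[(c)] $\HH$ is realized by a compact foliated space with smooth
leaves.
\end{itemize}
If $\HH$ is of class $C^k$, these conditions hold if and only if $\HH$ is
$C^k$ equivalent to the holonomy pseudogroup of a $C^k$ foliation of a
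closed manifold.
\end{theorem}

The proof is completed in the next section. The following lemma gives the
necessity of compressibility.

\begin{lemma}\label{l:necessity}
If $M$ is a compact foliated space realizing $\HH$, then there are a
generating finite system $\Delta$ and $\HH$-maps $\alpha:M\to|\Delta|$
and $\beta:|\Delta|\to M$.
\end{lemma}

\begin{proof}
Model $M$ on $\HH$ as in Lemma~\ref{l:holonomy}. Fix a metric on $M$,
flow boxes $V_1,\dots,V_m$ covering $M$, with their plaques identified
with Euclidean balls, and a partition of unity $\lambda_l$ with compact
supports in the $V_l$. Call a set \emph{$\epsilon$-small} if it is a path
connected subset of a leaf and has diameter less than $\epsilon$ in $M$.
By uniform continuity, there are $0<\epsilon_0<\dots<\epsilon_m$ with the
following properties. An $\epsilon_m$-small set that meets
$\supp\lambda_l$ lies in one plaque of $V_l$, and within a fixed compact
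subset of $V_l$. If it is $\epsilon_{l-1}$-small, then its convex hull in
that plaque is $\epsilon_l$-small.

Take a finite regular cover $\{U_i\}$ by flow boxes of diameter less than
$\epsilon_0/2$. Let $\Delta$ consist of their transversals $Z_i$ and
transition maps $h_{ij}$. Its graphs are the incidence graphs of the
lifted plaques in the manifolds $\wt M_z$, so $\Delta$ is generating. A
partition of unity $\nu=(\nu_i)$ subordinate to $\{U_i\}$ defines
$\alpha(x)=(\nu(x),(f_i(x))_{i\in\supp\nu(x)})$.

To define $\beta$, let $c_i(z_i)$ be the center of the plaque of $U_i$
over $z_i$. Given $(t,z)\in|\Delta|$, the plaques over the $z_i$,
$i\in\supp t$, meet each other, so their union $C_0$ is
$\epsilon_0$-small. Put $w_l=\sum_it_i\lambda_l(c_i(z_i))$; thus
$\sum w_l=1$. Define $\epsilon_l$-small sets $C_l$ and points
$x_l\in C_l$ by induction. If $w_l=0$, nothing is changed. If $w_l>0$,
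let $C_l$ be the convex hull of $C_{l-1}$ in its plaque of $V_l$. Let
$x_l$ be the barycenter, in that plaque, of $x_{l-1}$ with weight
$w_1+\dots+w_{l-1}$ and of the points $c_i(z_i)$ with weights $w_lt_i$.
Points of weight zero are ignored.

By induction, $x_l$ is defined and continuous where $w_1+\dots+w_l>0$,
because any point that appears or disappears does so with weight tending
to zero, and stays in a compact part of the chart. Set $\beta(t,z)=x_m$.
A point of $\wt{|\Delta|}$ over $(t,z)$ determines a lift of $C_0$ to
$\wt M$. This extends uniquely to $C_m$, which lies in a plaque, and so
$\beta$ is an $\HH$-map.
\end{proof}

The construction of $\alpha$ needs no foliation, as will be used later.

\begin{lemma}\label{l:nerve}
Every compact metrizable $\HH$-space $B$ has an $\HH$-map to the complex
of some finite system.
\end{lemma}

\begin{proof}
Choose compact sets $B_i'\subset B_i$, finite in number, whose interiors
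cover $B$. There is $\eta>0$ such that, on each subset of
$B_i'\cap B_j'$ of diameter less than $\eta$, the map $\gamma_{ij}$ is
given by the germs of a single element of $\HH$. Take a finite open cover
by sets $N_a\subset B'_{i(a)}$ of diameter less than $\eta$. Put $Z_a=Z$.
For $a\ne b$, let $h_{ab}=h_{ba}^{-1}$ represent $\gamma_{i(a)i(b)}$ on
$N_a\cap N_b$. A partition of unity $\nu$ subordinate to $\{N_a\}$ gives
the map $x\mapsto(\nu(x),(f_{i(a)}(x))_{a\in\supp\nu(x)})$.
\end{proof}

\section{Closing up flat foliated spaces}

\begin{defn}
A foliated space $E$ modeled on $\HH$ is \emph{flat} if it is endowed
with a map $t:E\to\R^N$ such that the maps $(t,f_i)$ are local
homeomorphisms to $\R^N\times Z$. They serve as smooth charts.
\end{defn}

Foliated spaces are always Hausdorff and second countable. Open subsets
of a flat one are flat, and so are its products with Euclidean spaces.
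For $e\in E$ and small $v\in\R^N$, let $e+v$ be the end of the path that
starts at $e$, lies in its leaf, and lifts the segment from $t(e)$ to
$t(e)+v$. This is an $\HH$-map of $(e,v)$. If $e$ ranges in a compact
set, it is defined for $v$ in a fixed ball.

Every finite system has a flat thickening. For $t\in\R^I$, put
$\sigma(t)=\{i\mid t_i\ge0\}$, and let
$$
E(\Delta)=\{(t,z)\mid t\in\R^I,\ \max t_i>0,\ z\in Z_{\sigma(t)}\}\;.
$$
The map $(t,z_i)$ sends $\{t_i>0\}$ bijectively onto a subset of
$\R^I\times Z_i$. This subset is open, because
$\sigma(t')\subset\sigma(t)$ for $t'$ near $t$. With these charts,
$E(\Delta)$ is a flat foliated space; it is Hausdorff since points with
the same $t$ lie in a common chart. There are $\HH$-maps
\begin{equation}\label{e:thickening}
a:|\Delta|\to E(\Delta)\;,\qquad b:E(\Delta)\to|\Delta|\;.
\end{equation}
The first subtracts $1/(2\,\#I)$ from every $t_i$. The second replaces
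each $t_i$ by its positive part and normalizes the sum. Both discard the
coordinates $z_i$ that are no longer needed.

\begin{prop}\label{p:closing}
Let $r$ be a compression of a flat foliated space $E$. Suppose that, for
every $z\in Z$, the set $r(\wt E_z)$ is nonempty and is contained in one
component of $\wt E_z$. Then there is a compact smooth foliated space
$M$, modeled on $\HH$, such that every $\wt M_z$ is nonempty and
connected.
\end{prop}

\begin{proof}
Approximate $t\circ r$ uniformly by a smooth map $\varphi:E\to\R^N$. This
is done with a partition of unity or, in the analytic case, by the
density of analytic functions on a real analytic manifold \cite{Gr}. If
the approximation is close enough, $r+(\varphi-t\circ r)$ is a
compression, and it is homotopic to $r$ through $\HH$-maps. By
\eqref{e:local}, its local expression is
\begin{equation}\label{e:r}
(t,z)\mapsto(\varphi(t,z),h(z))\;,\qquad h\in\HH\;.
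\end{equation}
Thus $r$ may be assumed to be smooth and of this form. Fix a relatively
compact open set $E_0\subset E$ containing $\overline{r(E)}$.

\begin{claim}\label{cl:u}
There is a smooth map $u:E\to\R^m$, whose last two coordinates vanish,
such that $(r,t,u)$ is injective on $\overline{E_0}$.
\end{claim}

The map $(r,t)$ is locally injective by \eqref{e:r}. Hence the pairs of
distinct points of $\overline{E_0}$ at which it takes the same value form
a compact set. Finitely many smooth functions separate all these pairs.
Adding two zero functions to them gives $u$.

Now, for $v\in\R^N$ small and $w\in\R^m$, set
$$
F(e,v,w)=(r(e)+v,\ t(e),\ u(e)+w)\in E\times\R^N\times\R^m\;.
$$
This is an $\HH$-map, with local expression
$$
(t,z,v,w)\mapsto(\varphi(t,z)+v,\ h(z),\ t,\ u(t,z)+w)\;.
$$
One can solve successively for $t$, $z$, $v$ and $w$, so $F$ is a local
homeomorphism with smooth local inverses. It is injective on the compact
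set $\overline{E_0}\times\{0\}\times\{0\}$ by Claim~\ref{cl:u}, and
therefore on a neighborhood of that set.

Take open balls $D_1\subset\R^N$ and $D_2\subset\R^m$, centered at the
origin, containing $t(\overline{E_0})$ and $u(\overline{E_0})$. Put
$O=E_0\times D_1\times D_2$. For small $\delta\in(0,1)$, the formula
$$
\rho(e,v,w)=F(e,\delta v,\delta w)
$$
defines an open embedding $\rho:O\to O$ whose image has compact closure
in $O$. Since $\overline{\rho^{j+1}(O)}\subset\rho^j(O)$, the set
$A=\bigcap_j\rho^j(O)$ is compact, and $\rho^{-1}(A)=A$ by injectivity.
Let $M$ be the quotient of $O\setminus A$ by the equivalence relation
generated by $x\sim\rho(x)$, with projection $\pi$.

\begin{claim}\label{cl:compact}
$M$ is compact and Hausdorff, and $\pi$ is a local homeomorphism.
\end{claim}

Two points are equivalent when one of them is a forward iterate of the
other. In particular $\pi$ is open. For $x\in O\setminus A$, let
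$\ell(x)$ be the largest $j\ge0$ with $x\in\rho^j(O)$. Then
$\ell(\rho(x))=\ell(x)+1$. Moreover $\ell$ is locally bounded, because a
point outside $\rho^j(O)$ has a neighborhood disjoint from
$\rho^{j+1}(O)$. So any two points have neighborhoods that are related by
only finitely many iterates of $\rho$. It follows that the relation is
closed, and hence $M$ is Hausdorff. As $\rho$ has no periodic points
outside $A$, it also follows that $\pi$ is locally injective. Finally,
every class has a point with $\ell=1$, and thus meets the compact subset
$\overline{\rho(O)}\setminus\rho^2(O)$ of $O\setminus A$. This proves the
claim.

Use the local inverses of $\pi$ as charts. Two equivalent points differ
by a unique power of $\rho$, which is a smooth $\HH$-map. Therefore $M$
is a smooth foliated space modeled on $\HH$, and $\pi$ is an $\HH$-map
satisfying $\pi\circ\rho=\pi$, also on the principal bundles.

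\begin{claim}\label{cl:connected}
Every $\wt M_z$ is nonempty and connected.
\end{claim}

Let $D_2^*$ be the set of points of $D_2$ whose last two coordinates are
not both zero, and put $O^*=E_0\times D_1\times D_2^*$. The map $\rho$
multiplies those coordinates by $\delta$. So it preserves $O^*$, and
$O^*\cap A=\emptyset$. The manifold
$$
\wt{O^*}_z=(\wt{E_0})_z\times D_1\times D_2^*
$$
is nonempty and dense in $\wt O_z$. Hence its image meets every component
of $\wt M_z$.

Take $x,x'\in\wt{O^*}_z$. The first coordinates $e,e'$ of
$\rho(x),\rho(x')$ are joined by short segments to points of
$r(\wt E_z)$. By hypothesis, there is a path from $e$ to $e'$ in
$\wt E_z$. Its image under $r$ lies in $(\wt{E_0})_z$, and its ends are
joined by short segments in $(\wt{E_0})_z$ to the first coordinates of
$\rho^2(x)$ and $\rho^2(x')$. Since $D_1\times D_2^*$ is connected,
$\rho^2(x)$ and $\rho^2(x')$ are in the same component of $\wt{O^*}_z$.
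Their projections are $\pi(x)$ and $\pi(x')$, which proves the claim and
the proposition.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
If (a) holds, the map $\alpha\circ\beta$ given by
Lemma~\ref{l:necessity} has image in the compact set $\alpha(M)$, and (b)
follows.

Let $r$ be a compression of $|\Delta|$, with $\Delta$ generating. With
the maps \eqref{e:thickening}, $a\circ r\circ b$ is a compression of
$E(\Delta)$. It sends the fiber over $z$ into the image under $a$ of a
nonempty connected complex. Proposition~\ref{p:closing} and
Lemma~\ref{l:holonomy} give (c), and (c) obviously implies (a).

If $\HH$ is of class $C^k$, then the space $M$ so obtained is a closed
$C^k$ manifold, with a $C^k$ foliation whose transverse projections are
$C^k$ submersions to $Z$. The last assertion follows.
\end{proof}

\begin{cor}
For a pseudogroup of class $C^k$, the existence of a $C^k$ realization on
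a closed manifold depends only on its topological equivalence class.
\end{cor}

\begin{problem}
Bound the least dimension of the leaves of a realization in terms of
invariants of the pseudogroup.
\end{problem}

\section{Hyperbolic pseudogroups}

The pseudogroup $\HH$ is \emph{quasi-analytic} if any $h\in\HH$ that is
the identity on an open set is also the identity around every point of
$\dom h$ in the closure of that set \cite{Ha85}. This means that $\GG$ is
Hausdorff, and it holds for every pseudogroup of class $C^\omega$.

Let $\Sigma$ be a system of compact generation on $U$. The \emph{Cayley
graph} at $z\in Z$ has as vertices the germs $\gamma\in\GG_z$ with
$\gamma(z)\in U$, and $\gamma$ is joined to $g\gamma$ for $g\in\Sigma$.
If the group of germs at $z$ is trivial, this is the orbit in $U$ with
the metric studied in \cite[\S4]{AC}. For an integer $R\ge1$, the
\emph{Rips complex} $K_z$ has as simplices the nonempty sets of vertices
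of diameter at most $R$.

\begin{theorem}\label{t:rips}
Let $\HH$ be a compactly generated quasi-analytic pseudogroup on a finite
dimensional space $Z$. Assume that $\HH$ is of class $C^1$, or else that
its groups of germs are torsion free. If there are $\Sigma$ and $R$ such
that every $K_z$ is contractible, then $\HH$ is realizable.
\end{theorem}

By a theorem of Rips, the Rips complex of a $\delta$-hyperbolic graph is
contractible when $R$ is large enough in terms of $\delta$
\cite[III.$\Gamma$.3.23]{BH}. Together with Theorem~\ref{t:main}, this
gives the following.

\begin{cor}
Let $\HH$ be a quasi-analytic pseudogroup of class $C^k$. If its Cayley
graphs, for some system of compact generation, are $\delta$-hyperbolic
with a common $\delta$, then $\HH$ is realized by a $C^k$ foliation of a
closed manifold.
\end{cor}

Two lemmas are needed for the proof of Theorem~\ref{t:rips}. The first
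concerns a standard space attached to a groupoid; see \cite{Tu}.

Let $S\subset\GG$ consist of the germs of the identity of $U$ and of the
composites of at most $R$ elements of $\Sigma$. This set is open, and its
closure $\overline S$ is compact because the generators extend to the
closures of their domains. Two vertices $\gamma,\gamma'$ span a simplex
of $K_z$ exactly when $\gamma'\gamma^{-1}\in S$.

Let $Y$ be the space of probability measures $\mu$, each supported in one
set $\GG_z$, such that $\gamma'\gamma^{-1}\in\overline S$ for all
$\gamma,\gamma'\in\supp\mu$. These supports are finite. Give $Y$ the weak
topology. It maps continuously to $Z$, the groupoid acts on it by right
translation, and $K_z$ is contained in its fiber over $z$.

\begin{lemma}\label{l:Y}
The space $Y$ is locally compact and second countable. The action of
$\GG$ on $Y$ is proper, with compact quotient and finite stabilizers.
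\end{lemma}

\begin{proof}
If $\mu_j\to\mu$, then each point of $\supp\mu$ is a limit of points of
the sets $\supp\mu_j$. So the elements of $Y$ supported in a given
compact subset of $\GG$ form a compact set. If $N\subset\GG$ is open and
relatively compact, the measures with $\mu(N)>0$ form an open subset of
$Y$, and are supported in the compact set $\overline S\,\overline N$.
This gives local compactness. Second countability is inherited from
$\GG$.

Suppose that $\mu$ and $\mu\gamma$ give positive mass to $N$ and $N'$,
respectively. Then $\gamma\in\overline N^{-1}\overline S\,\overline{N'}$,
so the action is proper. Every orbit contains a measure with a unit in
its support, and this measure is supported in $\overline S$. So the
quotient is compact. The stabilizer of $\mu$ acts freely on the finite
set $\supp\mu$.
\end{proof}

The second lemma is a twisted form of the selection theorems for
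contractible values, and is proved by the usual method; compare
\cite{Us}.

\begin{lemma}\label{l:selection}
Suppose that every $K_z$ is contractible. If $C$ is a compact metrizable
$\HH$-space of finite covering dimension, then there is a continuous
equivariant map $\wt C\to Y$ that sends each $\wt C_z$ into $K_z$.
\end{lemma}

\begin{proof}
For $x\in C$, write $K^x=K_{f_i(x)}$. The different choices of $i$ are
identified by right translation by $\gamma_{ij}(x)$. It is enough to
choose $\mu_x\in K^x$ depending continuously on $x$.

The vertices of the complexes $K^x$ form an \'etale space over $C$. Since
$S$ is open, local sections that span a simplex at one point do so at the
nearby points. A \emph{patch} is an open set $O\subset C$ together with a
finite nonempty complex $L_O$, whose vertices are sections over $O$, and
whose simplices yield simplices of $K^x$ for all $x\in O$.

Fix a metric on $C$, and let $d=\dim C$. Finite covers
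$\OO_0,\dots,\OO_d$ by patches, and numbers
$\delta_0>\dots>\delta_d>0$, will be defined so that every ball of radius
$\delta_j$ lies in a patch of $\OO_j$. The cover $\OO_0$ is arbitrary.
Suppose that $\OO_0,\dots,\OO_{j-1}$ are given, and let $x\in C$. The
patches $O'$ of these covers that contain $x$ yield a finite subcomplex
$J\subset K^x$. Its inclusion in some larger finite subcomplex $L$ is
null-homotopic. Extend $L$ to a patch $O$ around $x$, of diameter less
than $\delta_{j-1}/2$. Take $O$ so small that it lies in all those $O'$,
and that restriction of sections defines simplicial maps
$L_{O'}\to J\subset L_O$. Finitely many such patches form $\OO_j$, and
$\delta_j$ is given by Lebesgue's lemma.

Take a finite open cover $\{N_a\}$ of $C$, with nerve of dimension at
most $d$ and mesh less than $\delta_d/4$. For each $j$-simplex $\sigma$
of the nerve, choose $x_\sigma\in\bigcap_{a\in\sigma}N_a$, and choose
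$O_\sigma\in\OO_j$ containing the ball of radius $\delta_j$ around
$x_\sigma$. The bounds on the diameters give $O_\sigma\subset O_\tau$ for
every proper face $\tau$ of $\sigma$.

Define maps $m_\sigma:\sigma\to L_{O_\sigma}$ by induction on the
dimension. The maps $m_\tau$, followed by restriction of sections, agree
with each other and define a map from $\partial\sigma$ to the subcomplex
$J$ of $L_{O_\sigma}$. This map is null-homotopic in $L_{O_\sigma}$, so
it extends to $\sigma$.

Let $\nu$ be the map from $C$ to the nerve given by a partition of unity
subordinate to $\{N_a\}$. If $\nu(x)\in\sigma$, then $x\in O_\sigma$. Let
$\mu_x$ be the point $m_\sigma(\nu(x))$, with its sections evaluated at
$x$. These definitions are compatible, and are continuous on the finitely
many closed sets $\nu^{-1}(\sigma)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:rips}]
Suppose first that the groups of germs are torsion free. By
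Lemma~\ref{l:Y}, the action on $Y$ is free and proper. As $\GG$ is
\'etale, $Y\to B=Y/\GG$ is a local homeomorphism, and its local sections
make $B$ a compact metrizable $\HH$-space with $\wt B=Y$. By
Lemma~\ref{l:nerve} and \eqref{e:thickening}, there is an $\HH$-map
$\alpha$ from $B$ to a flat foliated space $E$.

Let $E_0$ be a relatively compact open neighborhood of $\alpha(B)$. Its
closure is finite dimensional, so Lemma~\ref{l:selection} gives an
$\HH$-map $\beta:E_0\to B$. Then $\alpha\circ\beta$ is a compression of
$E_0$. It maps $(\wt{E_0})_z$ into $\alpha(K_z)$, which is a nonempty
connected subset of $(\wt{E_0})_z$. Proposition~\ref{p:closing} and
Lemma~\ref{l:holonomy} finish the proof in this case.

Now suppose that $\HH$ is of class $C^1$, with $\dim Z=q$. The pull-back
of $TZ\otimes\C$ to $Y$ has an invariant Hermitian metric, obtained by
averaging over the proper action with a compactly supported cut-off
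function. Let $Y'$ be its bundle of unitary frames. A germ of finite
order whose derivative is the identity is trivial, by Bochner's
linearization. So the action on $Y'$ is free, and $B=Y'/\GG$ is a compact
$\HH$-space. As before, it has an $\HH$-map to a flat foliated space $E$,
which may be shrunk to a relatively compact neighborhood of the image.

The bundle $TZ\otimes\C$ induces a bundle $Q$ over $E$. Choose a
continuous bundle surjection $\Pi:E\times\C^m\to Q$, and put
$$
E'=\{(e,A)\in E\times\Hom(\C^q,\C^m)\mid
\text{$\Pi_e\circ A$ is invertible}\}\;.
$$
This is a flat foliated space, and each point of $\wt{E'}_z$ carries,
equivariantly, a frame of $T_zZ\otimes\C$. A right inverse of $\Pi$ lifts
the map $B\to E$ to an $\HH$-map $\alpha:B\to E'$.

On a relatively compact open neighborhood $E_0$ of $\alpha(B)$, combine
the map of Lemma~\ref{l:selection} with the Gram--Schmidt process applied
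to those frames. The result is an $\HH$-map $\beta:E_0\to B$. It sends
$(\wt{E_0})_z$ into the part of $Y'$ over $K_z$, which is connected
because the unitary group is. So Proposition~\ref{p:closing} applies to
$\alpha\circ\beta$ again.
\end{proof}

\section{Lie foliations}

Let $\Gamma$ be a dense subgroup of a simply connected Lie group $G$, and
let $\HH$ be generated by the left translations by elements of $\Gamma$.
This is the basic example of an equicontinuous pseudogroup. An
$\HH$-space is now a space with a $\Gamma$-cover and an equivariant map
from the cover to $G$, and a smooth foliation modeled on $\HH$ is a
$G$-Lie foliation.

E.~Fedida's theorem \cite{Fe} states that, for a $G$-Lie foliation of a
closed connected manifold, the developing map on the cover associated to
the holonomy representation is a locally trivial fibration over $G$,
whose fibers are connected because $G$ is simply connected. By
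Lemma~\ref{l:holonomy} and Theorem~\ref{t:main}, $\HH$ is therefore
realizable if and only if $\Gamma$ is the holonomy group of such a
foliation. In that case $\Gamma$ itself is called realizable. Fedida's
fibration is the form that the pushing of leaves in \cite{AC} takes in
this setting. It will be seen that its homotopical content suffices to
recover a foliation.

Let $K$ be a maximal compact subgroup of $G$. Then $X=G/K$ is
diffeomorphic to some $\R^n$. Give $X$ an invariant Riemannian metric and
a base point $o$. If $P$ is a $\Gamma$-cover of a finite complex, there
is an equivariant map $p:P\to X$, unique up to bounded distance. Write
$P_R=p^{-1}(B(o,R))$.

\begin{theorem}\label{t:lie}
A dense subgroup $\Gamma$ of $G$ is the holonomy group of a $G$-Lie
foliation of a closed manifold if and only if some finite complex has a
connected $\Gamma$-cover $P$ with the following property:
\begin{itemize}
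\item[$(*)$] for all $j\ge0$ and $R>0$, there is $R'$ such that every map
$(D^j,S^{j-1})\to(P,P_R)$ is homotopic, relative to $S^{j-1}$, to a map
into $P_{R'}$.
\end{itemize}
\end{theorem}

\begin{proof}
If $M$ realizes $\Gamma$, triangulate it. Let $P$ be its $\Gamma$-cover,
and let $p$ be the developing map followed by $G\to X$. Then $p$ is a
fibration. Each ball of $X$ lies in a compact contractible polyhedron
$Q$, and the pair $(P,p^{-1}(Q))$ is $j$-connected for all $j$ because
$(X,Q)$ is. This gives $(*)$.

Conversely, embed $P/\Gamma$ as a polyhedron in some $\R^N$, and take a
connected open neighborhood $W$ that retracts onto it. The retraction
induces a connected $\Gamma$-cover $\wt W\supset P$ of $W$, and an
equivariant retraction $\wt W\to P$. The space
$E=(\wt W\times G)/\Gamma$ is a flat foliated manifold, and its fibers
$\wt E_z\cong\wt W$ are connected.

\begin{claim}\label{cl:psi}
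There are an equivariant map $\Psi:\wt W\times X\to P$ and a constant $c$
such that $d(p\Psi(y,x),x)\le c$ for all $(y,x)$.
\end{claim}

Every point of $X$ is within distance $1$ of the orbit $\Gamma o$. So
$(*)$ holds for balls with any center, with $R'$ independent of the
center. Triangulate the manifold $(\wt W\times X)/\Gamma$ so finely that
each lifted simplex projects to a set of diameter at most $1$ in $X$.
Start with the map $\wt W\times X\to\wt W\to P$, and suppose that it has
been deformed equivariantly so as to satisfy the estimate on the
$(j-1)$-skeleton, with a constant $c_{j-1}$.

Choose one $j$-simplex in each orbit, and a point $x$ of its projection
to $X$. Its boundary is mapped into $p^{-1}(B(x,c_{j-1}+2))$. By $(*)$,
the simplex can be deformed, relative to its boundary, into
$p^{-1}(B(x,R'))$, where $R'$ does not depend on the simplex. Extend
these deformations by equivariance and by the homotopy extension
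property. The estimate now holds on the $j$-skeleton, with
$c_j=\max\{c_{j-1},R'+1\}$. The induction starts at $j=0$, where the
boundary is empty, and ends at $j=N+n$. This proves the claim.

The formula $r[y,g]=[\Psi(y,gK),g]$ defines an $\HH$-map $E\to E$. Its
image is contained in
$$
\{[y,g]\mid y\in P,\ d(p(y),gK)\le c\}\;,
$$
which is compact since $P/\Gamma$ and $K$ are compact.
Proposition~\ref{p:closing} completes the proof.
\end{proof}

The hypothesis of the next result is the controlled connectivity, in all
dimensions, that R.~Bieri and R.~Geoghegan introduced for actions on
spaces of nonpositive curvature \cite{BG}.

\begin{cor}
Suppose that $\Gamma$ has a finite classifying complex, with universal
cover $P$. If, for all $j$ and $R$, there is $R'$ such that every map
$S^j\to P_R$ is null-homotopic in $P_{R'}$, then $\Gamma$ is realizable.
\end{cor}

\begin{proof}
Since $P$ is contractible, two discs in $P$ with the same boundary are
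homotopic relative to it. So $(*)$ holds.
\end{proof}

No finiteness assumption beyond compact generation is needed when $X$ is
a point or a line. The relators used below have a single lowest and a
single highest edge, as in K.~Brown's criterion for one-relator groups
\cite{Br}. The result is an analogue, in arbitrary codimension, of
Meigniez's realization theorems in dimension one \cite{Me16}.

\begin{theorem}\label{t:line}
If $\dim G/K\le1$, then a dense subgroup of $G$ is the holonomy group of
a $G$-Lie foliation of a closed manifold if and only if the pseudogroup
that it generates is compactly generated.
\end{theorem}

\begin{proof}
Only sufficiency has to be proved. An element of a system of compact
generation is locally a translation, and involves only finitely many
elements of $\Gamma$ because it extends to the compact closure of its
domain. If $G$ is compact, it follows that $\Gamma$ is finitely
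generated, and any Cayley graph satisfies $(*)$.

If $\dim G/K=1$, the Levi decomposition gives $G=\R\times K$. Let
$\chi:\Gamma\to\R$ be the projection, and use compact generation on
$U=(-1,1)\times K$. Any $\gamma$ with $|\chi(\gamma)|<2$ takes some point
of $U$ into $U$. So there is a finite set $\Sigma\subset\Gamma$, on which
$|\chi|<2$, such that every such $\gamma$ is a word in $\Sigma^{\pm1}$
whose terminal segments satisfy $|\chi|<2$. Its initial segments then
satisfy $|\chi|<4$. Since $\chi(\Gamma)$ is dense, $\Sigma$ generates
$\Gamma$.

Choose $a\in\Gamma$ with $\chi(a)>5$, and put $h=2\chi(a)$. Form the
Cayley graph for $\Sigma$ and the additional letter $a$. For
$s\in\Sigma$, say that the edge from $\gamma$ to $\gamma s$ has
\emph{height} $\chi(\gamma)$; the $a$-edges are given no height. Let
$w_s$ and $w_s'$ be words as above representing $a^{-1}sa$ and $asa^{-1}$.
The word
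$$
\rho_s=\big(s\,a\,w_s^{-1}a^{-1}\big)\;
a^{2}\big(s\,a^{-1}(w_s')^{-1}a\big)a^{-2}
$$
is trivial in $\Gamma$. Consider the loop that it describes from the
identity. Its two displayed letters $s$ give edges of heights $0$ and
$h$. All its other $\Sigma$-edges have heights in
$(\chi(a)-4,\chi(a)+4)\subset(1,h-1)$.

Let $P$ be obtained by attaching a $2$-cell along every translate of
every such loop. It is a connected $\Gamma$-cover of a finite complex.
Each $\Sigma$-edge is the highest edge of exactly one cell, and the
lowest edge of exactly one cell. For an interval $J$, let $P(J)$ consist
of all vertices and $a$-edges, the $\Sigma$-edges with heights in $J$,
and the cells all of whose $\Sigma$-edges have heights in $J$.

Suppose that $b-b'\ge h$. Then $P([b',b+1])$ is obtained from $P([b',b])$
by adding the edges with heights in $(b,b+1]$, and the cells of which
they are the highest edges. Each new edge occurs once in the boundary of
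its cell, and the rest of that boundary is in $P([b',b])$. So
$P([b',b+1])$ deformation retracts onto $P([b',b])$. The same holds for
$P([b'-1,b])$, using the lowest edges. It follows that the inclusion
$P([-b,b])\subset P$ is a homotopy equivalence when $2b\ge h$.

Take $p:P\to\R$ extending $\chi$ and affine on the edges. Given $R$,
choose $b\ge h/2$ so that $P_R\subset P([-b,b])$. Any disc with boundary
in $P_R$ can be deformed into $P([-b,b])$ relative to its boundary. For
$R'>R$ large enough, the part of $P([-b,b])$ outside $P_{R'}$ consists of
rays in the lines formed by the $a$-edges, with nothing else attached to
them. Shrinking these rays gives $(*)$, and Theorem~\ref{t:lie} applies.
\end{proof}

\begin{thebibliography}{00}

\bibitem{AC} J.~A.~\'Alvarez L\'opez and A.~Candel, {\em Equicontinuous
foliated spaces}, Math. Z. {\bf 263} (2009), 725--774; arXiv:1311.3490.

\bibitem{AM} J.~A.~\'Alvarez L\'opez and M.~F.~Moreira Galicia, {\em
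Topological Molino's theory}, arXiv:1307.1276.

\bibitem{BG} R.~Bieri and R.~Geoghegan, {\em Connectivity properties of
group actions on non-positively curved spaces}, Mem. Amer. Math. Soc.
{\bf 161} (2003), no.~765.

\bibitem{BH} M.~R.~Bridson and A.~Haefliger, {\em Metric Spaces of
Non-Positive Curvature}, Springer, Berlin, 1999.

\bibitem{Br} K.~S.~Brown, {\em Trees, valuations, and the
Bieri--Neumann--Strebel invariant}, Invent. Math. {\bf 90} (1987),
479--504.

\bibitem{CC} A.~Candel and L.~Conlon, {\em Foliations I}, Amer. Math.
Soc., Providence, 2000.

\bibitem{CG} A.~Casson and D.~H.~Gottlieb, {\em Fibrations with compact
fibres}, Amer. J. Math. {\bf 99} (1977), 159--189.

\bibitem{Fe} E.~Fedida, {\em Sur les feuilletages de Lie}, C. R. Acad.
Sci. Paris S\'er. A {\bf 272} (1971), 999--1001.

\bibitem{Gh} E.~Ghys, {\em Groupes d'holonomie des feuilletages de Lie},
Indag. Math. {\bf 47} (1985), 173--182.

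\bibitem{Gr} H.~Grauert, {\em On Levi's problem and the imbedding of
real-analytic manifolds}, Ann. of Math. {\bf 68} (1958), 460--472.

\bibitem{Ha84} A.~Haefliger, {\em Groupo\"\i des d'holonomie et
classifiants}, Ast\'erisque {\bf 116} (1984), 70--97.

\bibitem{Ha85} A.~Haefliger, {\em Pseudogroups of local isometries},
Differential Geometry (Santiago de Compostela, 1984), Res. Notes in Math.
{\bf 131}, Pitman, Boston, 1985, pp.~174--197.

\bibitem{Ha02} A.~Haefliger, {\em Foliations and compactly generated
pseudogroups}, Foliations: Geometry and Dynamics (Warsaw, 2000), World
Scientific, 2002, pp.~275--295.

\bibitem{HMM} G.~Hector, S.~Matsumoto and G.~Meigniez, {\em Ends of
leaves of Lie foliations}, J. Math. Soc. Japan {\bf 57} (2005), 753--779.

\bibitem{Hi} M.~W.~Hirsch, {\em A stable analytic foliation with only
exceptional minimal sets}, Dynamical Systems (Warwick, 1974), Lecture
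Notes in Math. {\bf 468}, Springer, 1975, pp.~9--10.

\bibitem{Ka} M.~Kato, {\em Compact complex manifolds containing
``global'' spherical shells~I}, Proc. Internat. Sympos. Algebraic
Geometry (Kyoto, 1977), Kinokuniya, Tokyo, 1978, pp.~45--84.

\bibitem{Ma} M.~Mather, {\em Counting homotopy types of manifolds},
Topology {\bf 4} (1965), 93--94.

\bibitem{Me95} G.~Meigniez, {\em Feuilletages de Lie r\'esolubles}, Ann.
Fac. Sci. Toulouse Math. (6) {\bf 4} (1995), 801--817.

\bibitem{Me97} G.~Meigniez, {\em Holonomy groups of solvable Lie
foliations}, Integrable Systems and Foliations, Progr. Math. {\bf 145},
Birkh\"auser, Boston, 1997, pp.~107--146.

\bibitem{Me10} G.~Meigniez, {\em A compactly generated pseudogroup which
is not realizable}, J. Math. Soc. Japan {\bf 62} (2010);
arXiv:0909.1019.

\bibitem{Me16} G.~Meigniez, {\em Realizing compactly generated
pseudo-groups of dimension one}, J. Math. Soc. Japan {\bf 68} (2016);
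arXiv:1409.7656.

\bibitem{Ra} N.~Raimbaud, {\em Compact generation for Lie groupoids},
arXiv:0904.4614.

\bibitem{Tu} J.-L.~Tu, {\em La conjecture de Novikov pour les
feuilletages hyperboliques}, $K$-Theory {\bf 16} (1999), 129--184.

\bibitem{Us} V.~V.~Uspenskij, {\em A selection theorem for $C$-spaces},
Topology Appl. {\bf 85} (1998), 351--374.

\end{thebibliography}

\end{document}
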